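\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sp}{{\mathbb S^d}}
\newcommand{\im}[1]{\int_M{#1}\,d\mu}
\newcommand{\io}[1]{\int_\Omega{#1}\,d\mu}

\title[Duality, diffusion and Obata's theorem]{Onofri and logarithmic Hardy-Littlewood-Sobolev inequalities: duality, diffusion and Obata's theorem for the $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In dimension $d$, the Onofri-Beckner inequality involves an operator of order $d$ and is dual to the logarithmic Hardy-Littlewood-Sobolev inequality. We use the dual formulation to classify critical points on closed manifolds with positive Ricci curvature. The main consequence is Obata's theorem for Branson's $Q$-curvature in every even dimension: a metric with constant $Q$-curvature which is conformal to an Einstein metric of positive scalar curvature is itself Einstein. Away from the sphere we also give an explicit estimate for metrics whose $Q$-curvature is only pinched. The same comparison yields global convergence, with an explicit rate, for the associated nonlinear diffusion, and uniqueness for all orders between $d$ and $d+2$.
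\end{abstract}
\maketitle

\section{Introduction}\label{Sec:Intro}

Onofri's inequality and the logarithmic Hardy-Littlewood-Sobolev inequality are Legendre transforms of one another. This remains true on the sphere $\Sp$ in any dimension, once the Laplacian is replaced by the conformally covariant operator of order $d$: see \cite{Bec,CL}. In \cite{Dol}, J.~Dolbeault compared such pairs of dual inequalities along nonlinear diffusion flows and suggested, in view of \cite{CCL} as well, that flows should have many further uses.

For second order operators, this program has been carried out in \cite{DEL,DEJ}. Flows not only prove sharp inequalities. They also show, on manifolds with positive Ricci curvature, that the Euler-Lagrange equations have no solutions besides the optimal functions. The prototype of these rigidity results is M.~Obata's theorem \cite{Oba} on metrics with constant scalar curvature which are conformal to an Einstein metric; also see \cite{BVV}. All these proofs rest on Bochner's formula, and no analogous computation is known for operators of arbitrary order. We shall see that, for the operator of order $d$, duality provides a substitute.

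\medskip Throughout the paper, $(M,g)$ is a closed connected manifold of dimension $d\ge2$ such that
\begin{equation}\label{Ric}
\mathrm{Ric}\ge(d-1)\,g\,,
\end{equation}
and $\mu$ is its Riemannian measure, normalized by $\mu(M)=1$. If $D\le\pi$ is the diameter, let
\[
\gamma:=\left(\frac{\int_0^{\pi/2}\cos^{d-1}t\,dt}{\int_0^{D/2}\cos^{d-1}t\,dt}\right)^{1/d}\ge1\,.
\]
By S.-Y.~Cheng's theorem \cite{Cheng}, $\gamma>1$ unless $M$ is the round sphere. For $s>0$, define
\[
\mathsf P_s:=\frac{\Gamma(\mathsf B+\frac12+s)}{\Gamma(\mathsf B+\frac12-s)}\quad\mbox{with}\quad\mathsf B:=\sqrt{-\Delta+\tfrac14\,(d-1)^2}\,,\qquad\mathsf P:=\mathsf P_{d/2}\,.
\]
If $s=k$ is an integer, then
\[
\mathsf P_k=\prod_{j=1}^k\Big(-\Delta+\big(\tfrac d2-j\big)\big(\tfrac d2+j-1\big)\Big)\,.
\]
When equality holds in \eqref{Ric}, this is the GJMS operator of order $2k$. If moreover $d$ is even, Branson's $Q$-curvature of $\tilde g=e^{2u}g$ is given by
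\begin{equation}\label{Q}
Q_{\tilde g}\,e^{du}=\mathsf Pu+(d-1)!\,.
\end{equation}
We refer to \cite{Bra,Gov} for these two facts. Our main result is the following.

\begin{theorem}\label{Thm:Obata}
Assume that $d$ is even, that $\mathrm{Ric}=(d-1)\,g$ and that $M$ is not the round sphere. Then any metric conformal to $g$ with constant $Q$-curvature is a constant multiple of $g$.

More generally, let $\tilde g$ be conformal to $g$, with the same volume. If $Q_{\tilde g}>0$ and $\Lambda:=\max Q_{\tilde g}/\min Q_{\tilde g}<\gamma^2$, then
\[
\frac{\gamma^2-\Lambda}{\gamma^2-1}\;g\le\tilde g\le\frac{\gamma^2-1}{\gamma^2-\Lambda}\;g\,.
\]
\end{theorem}

On the sphere, conformal metrics with constant $Q$-curvature are round, as shown by the method of moving planes in \cite{CY,WX}. Obata's statement therefore holds on all closed Einstein manifolds of even dimension and positive scalar curvature.

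The closest earlier result is due to J.~V\'etois \cite{Vet}. He proved uniqueness for the fourth order $Q$-curvature on Einstein manifolds, which covers the first part of Theorem~\ref{Thm:Obata} when $d=4$. His integral identity has been simplified and extended in \cite{Case,LW}, and is specific to the fourth order. For orders larger than four, we are not aware of any uniqueness result except on the sphere and its quotients. The recent papers \cite{GLWY,GKSV} on the Onofri-Beckner inequality and its dual deal with the sphere, under moment constraints.

Theorem~\ref{Thm:Obata} is a special case of an estimate which holds in any dimension and requires only \eqref{Ric}.

\begin{theorem}\label{Thm:Pinching}
Let $q$ be a smooth positive function, $\Lambda=\max q/\min q$ and $0<\lambda<\gamma^2/\Lambda$. If $u$ is a smooth solution of
\begin{equation}\label{MF}
\mathsf Pu=\lambda\,(d-1)!\left(\frac{q\,e^{du}}{\im{q\,e^{du}}}-1\right),\qquad\im{e^{du}}=1\,,
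\end{equation}
then
\[
\|u\|_\infty\le\frac12\,\log\left(\frac{\gamma^2-\lambda}{\gamma^2-\lambda\,\Lambda}\right).
\]
In particular, $u=0$ if $q$ is constant.
\end{theorem}

The operator $\mathsf P$ is nonnegative and its kernel consists of the constants. For a probability density $\rho$, let $\mathsf G\rho:=(d-1)!\,\mathsf P^{-1}(\rho-1)$, with zero average. When $q$ is constant, \eqref{MF} means that $\rho=e^{du}$ is a critical point of the logarithmic Hardy-Littlewood-Sobolev functional
\[
\mathsf H_\lambda[\rho]:=\im{\rho\,\log\rho}-\frac{\lambda\,d}2\im{\rho\,\mathsf G\rho}\,.
\]
This functional decreases along the flow
\begin{equation}\label{Flow}
\frac{\partial\rho}{\partial t}=\Delta\rho-\lambda\,d\;\nabla\cdot(\rho\,\nabla\mathsf G\rho)\,,
\end{equation}
which is of second order whatever the order of $\mathsf P$. It is the Keller-Segel system if $d=2$, and the analog on $M$ of the model of \cite{CPS} if $d\ge3$.

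\begin{theorem}\label{Thm:Flow}
Assume that $0<\lambda<\gamma^2$. Let $\rho^{\rm in}$ be a smooth positive probability density and $\Lambda=\max\rho^{\rm in}/\min\rho^{\rm in}$. Then the solution of \eqref{Flow} with initial datum $\rho^{\rm in}$ is global and
\[
\|\log\rho(t)\|_\infty\le\frac d2\,\log\Big(1+(\Lambda-1)\,e^{-d\,(\gamma^2-\lambda)\,t}\Big)\quad\forall\,t\ge0\,.
\]
\end{theorem}

On the sphere, $\gamma=1$ and $d\,(1-\lambda)$ is exactly the decay rate of the linearized equation. Integrating along the flow gives both dual inequalities, with remainder terms: see Corollary~\ref{Cor:Ineq}.

\medskip Our last result deals with orders larger than the dimension. The dual inequality is then the reversed Hardy-Littlewood-Sobolev inequality.

\begin{theorem}\label{Thm:Above}
Assume that $M$ is not the round sphere, $\frac d2<s<\frac d2+1$ and $p=\frac{2s+d}{2s-d}$. The only smooth positive solution of
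\begin{equation}\label{Neg}
\mathsf P_sw=\mathsf P_s(1)\,w^{-p}
\end{equation}
is $w=1$. In particular, if $d$ is odd and $\mathrm{Ric}=(d-1)\,g$, the conformal metrics with constant $Q$-curvature of order $d+1$ are the constant multiples of $g$.
\end{theorem}

The last statement is due to \cite{Vet} when $d=3$. We refer to \cite{Li,FKT} for the sphere.

\medskip The proofs are based on one observation. After inversion of $\mathsf P$, the quantity $-\Delta u$ is given by an average of the heat semigroup, so that it can be estimated with an isoperimetric inequality. Conformal factors of the round sphere then act as barriers for the \emph{concentration} of $e^{du}$, and the equation improves any such barrier.

Several ingredients are classical. Comparison of concentrations goes back to G.~Talenti \cite{Tal} and C.~Bandle \cite{Ban}; see \cite{Ber} for manifolds. Isoperimetric inequalities have long been used for two-dimensional mean field equations, for instance in \cite{Ban,Lin}. For the Keller-Segel system, rearrangements appear in \cite{DNR}, and stationary profiles serve as barriers for the cumulated mass in \cite{BKLN}. What is new here is the use of these tools for an operator of order $d$, through the factorization \eqref{Fact}, and the contraction argument of Section~\ref{Sec:Proof}.

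\section{Rigidity and pinching}\label{Sec:Rigidity}

In this section we establish Theorems~\ref{Thm:Obata} and~\ref{Thm:Pinching}, after some preparation.

\subsection{Comparison with the sphere}

A function on $\Sp$ is \emph{zonal} if it depends only on the polar angle $\psi\in[0,\pi]$. We regard it as a function of the normalized volume $v\in[0,1]$ of the cap of radius $\psi$, and a prime denotes $d/dv$. With $I(v):=dv/d\psi$, any smooth zonal function $H$ satisfies
\begin{equation}\label{Zonal}
\int_0^v\Delta H=I(v)^2\,H'(v)\,.
\end{equation}
Operators on $M$ and on $\Sp$ are denoted by the same letters. According to P.~B\'erard, G.~Besson and S.~Gallot \cite{BBG}, Condition \eqref{Ric} implies that
\begin{equation}\label{Iso}
\frac{|\partial\Omega|}{|M|}\ge\gamma\,I\big(\mu(\Omega)\big)
\end{equation}
for any smooth open set $\Omega\subset M$.

For a function $h$ on $M$, let $h^*$ be its nonincreasing rearrangement on $[0,1]$.

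\begin{lemma}\label{Lem:Flux}
If $h$ is smooth, then $h^*$ is locally Lipschitz on $(0,1)$. If $h^*(v)$ is a regular value of $h$, then $\Omega_v:=\{h>h^*(v)\}$ has measure $v$ and
\[
-\,\gamma^2\,I(v)^2\,(h^*)'(v)\le\int_{\Omega_v}(-\Delta h)\,d\mu\,.
\]
At almost any other $v$, we have $(h^*)'(v)=0$.
\end{lemma}

\begin{proof}
If $0<v_1<v_2<1$, the coarea formula and \eqref{Iso} give
\[
\big(h^*(v_1)-h^*(v_2)\big)\min_{[v_1,v_2]}I\le\|\nabla h\|_\infty\,(v_2-v_1)\,.
\]
Hence $h^*$ is locally Lipschitz. Its derivative therefore vanishes almost everywhere on the preimage of a null set, and the last assertion follows from Sard's theorem.

Near a regular value, the distribution function of $h$ is of class $C^1$. Let $d\sigma$ be the surface measure divided by $|M|$. Then $\mu(\Omega_v)=v$ and
\[
-\frac1{(h^*)'(v)}=\int_{\partial\Omega_v}\frac{d\sigma}{|\nabla h|}\,,\qquad\int_{\Omega_v}(-\Delta h)\,d\mu=\int_{\partial\Omega_v}|\nabla h|\,d\sigma\,.
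\]
By the Cauchy-Schwarz inequality and \eqref{Iso}, the product of these two quantities is at least $\gamma^2I(v)^2$.
\end{proof}

Let $f$ be a function on $M$ and $F$ a zonal function with $\im f=\int_0^1F$. We define
\[
\delta(f,F):=\max_{0\le v\le1}\int_0^v(f^*-F)=\sup_{\Omega\subset M}\left(\io f-\int_0^{\mu(\Omega)}F\right)\ge0
\]
and write $f\prec F$ if $\delta(f,F)=0$. We shall use the following \emph{single crossing} criterion: if $f^*-F$ is nonpositive on some interval $(0,v_0)$ and nonnegative on $(v_0,1)$, then $f\prec F$.

\begin{lemma}\label{Lem:Heat}
For smooth $f$ and $F$ as above and any $t\ge0$, we have
\[
\delta(e^{t\Delta}f,e^{t\Delta}F)\le\delta(f,F)\,.
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $h-\varepsilon\,\Delta h=f$ on $M$ and $H-\varepsilon\,\Delta H=F$ on $\Sp$. We claim that
\begin{equation}\label{Res}
\int_0^vh^*-\varepsilon\,I^2\,(h^*)'\le\int_0^vf^*\quad\mbox{for a.e. }v\,.
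\end{equation}
If $h^*(v)$ is a regular value, we integrate the equation on $\Omega_v$ and use Lemma~\ref{Lem:Flux} and $\gamma\ge1$. At almost any other $v$, we have $(h^*)'(v)=0$. For any set $\Omega$ of measure $v$, the function $\chi=(1-\varepsilon\Delta)^{-1}\mathbf 1_\Omega$ takes values in $[0,1]$ and has integral $v$. Hence $\io h=\im{f\chi}\le\int_0^vf^*$, and \eqref{Res} holds again.

On the sphere, \eqref{Zonal} gives $\int_0^vH-\varepsilon\,I^2H'=\int_0^vF$. Thus $\mathcal D(v):=\int_0^v(h^*-H)$ satisfies
\[
\mathcal D-\varepsilon\,I^2\,\mathcal D''\le\delta(f,F)\quad\mbox{a.e.}\,,\qquad\mathcal D(0)=\mathcal D(1)=0\,.
\]
It is convex on each interval on which it exceeds $\delta(f,F)$, so there is no such interval. This proves that $\delta(h,H)\le\delta(f,F)$. We conclude by iteration, because $(1-\frac tn\Delta)^{-n}\to e^{t\Delta}$ strongly in $\mathrm L^2$ and $\delta$ is continuous for the $\mathrm L^1$ norm.
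\end{proof}

\subsection{The dual formulation}

Let $s=\frac d2+\tau$ with $0\le\tau<1$. The functional equation of the $\Gamma$ function shows that
\begin{equation}\label{Fact}
\mathsf P_s=(-\Delta-c)\,\mathsf P_{s-1}\quad\mbox{with}\quad c:=\tau\,(d-1+\tau)\in[0,d)\,.
\end{equation}
Here $\mathsf P_0$ is the identity. If $s>1$, we have $\mathsf B+\frac32-s\ge1-\tau>0$, and Euler's Beta integral gives
\[
\mathsf P_{s-1}^{-1}=\frac1{\Gamma(2s-2)}\int_0^\infty e^{-r\,(\mathsf B+\frac32-s)}\,(1-e^{-r})^{2s-3}\,dr\,.
\]
On the other hand, the subordination formula reads
\[
e^{-r\mathsf B}=\frac r{2\sqrt\pi}\int_0^\infty e^{-\frac{r^2}{4t}-\frac{(d-1)^2}4\,t}\,e^{t\Delta}\,\frac{dt}{t^{3/2}}\,.
\]
In all cases, we obtain
\begin{equation}\label{K}
\mathsf K:=\mathsf P_{s-1}(1)\,\mathsf P_{s-1}^{-1}=\int_0^\infty e^{t\Delta}\,d\nu(t)
\end{equation}
for a probability measure $\nu$ which depends only on $d$ and $s$. In particular, $\nu$ is the same on $M$ and on $\Sp$.

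Until Section~\ref{Sec:Above} we take $\tau=0$. Since $\mathsf P_{d/2-1}(1)=(d-2)!$, we have
\begin{equation}\label{DeltaG}
-\Delta\,\mathsf G\rho=(d-1)\,(\mathsf K\rho-1)\,.
\end{equation}

The barriers are the Jacobians of the conformal dilations of $\Sp$. For $\eta\ge0$ and $z:=1-\cos\psi$, let
\[
\rho_\eta:=\frac{(1+2\eta)^{d/2}}{(1+\eta\,z)^d}\,,\qquad U_\eta:=\frac1d\,\log\rho_\eta\,,\qquad R_\eta(v):=\int_0^v\rho_\eta\,.
\]
These are probability densities, and
\begin{equation}\label{Slope}
-\,\partial_\psi U_\eta=\frac{\eta\,\sin\psi}{1+\eta\,z}\,.
\end{equation}
The conformal covariance of $\mathsf P_s$ on the sphere (see \cite{Bec,Bra,FKT}) gives
\begin{equation}\label{Cov}
\mathsf PU_\eta=(d-1)!\,(\rho_\eta-1)\,,\qquad\mathsf P_s\,\rho_\eta^{\frac{d-2s}{2d}}=\mathsf P_s(1)\,\rho_\eta^{\frac{d+2s}{2d}}\,.
\end{equation}
By letting $v\to0$ and $v\to1$ in the definition of $\prec$, we also see that
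\begin{equation}\label{Sup}
\rho\prec\rho_\eta\quad\Longrightarrow\quad(1+2\eta)^{-d/2}\le\rho\le(1+2\eta)^{d/2}\,.
\end{equation}

\begin{proposition}\label{Prop:Key}
Let $\rho$ be a smooth probability density on $M$ and $\eta\ge0$. For any set $\Omega$ of measure $v\in(0,1)$, we have
\[
\io{(-\Delta\,\mathsf G\rho)}\le-\,I(v)^2\,U_\eta'(v)+(d-1)\,\delta(\rho,\rho_\eta)\,.
\]
\end{proposition}

\begin{proof}
By \eqref{K} and Lemma~\ref{Lem:Heat},
\[
\io{(\mathsf K\rho-1)}\le\int_0^v(\mathsf K\rho_\eta-1)+\delta(\rho,\rho_\eta)\,.
\]
By \eqref{DeltaG} and \eqref{Cov}, $(d-1)(\mathsf K\rho_\eta-1)=-\Delta U_\eta$. It remains to apply \eqref{DeltaG} on $M$ and \eqref{Zonal} on $\Sp$.
\end{proof}

The next lemma takes care of the weight $q$. Applied with $\rho=1$, it also provides a first barrier for any positive density.

\begin{lemma}\label{Lem:Weight}
Let $\rho\prec\rho_\eta$ be a positive probability density, $q$ a continuous positive function and $\Lambda=\max q/\min q$. Then
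\[
\frac{q\,\rho}{\im{q\,\rho}}\prec\rho_{\tilde\eta}\quad\mbox{with}\quad1+2\tilde\eta=\Lambda\,(1+2\eta)\,.
\]
\end{lemma}

\begin{proof}
Let $y=\log\tan(\psi/2)$ and
\[
\Phi(y):=\frac1Z\int_{-\infty}^y\frac{dr}{\cosh^dr}\,,\qquad Z:=\int_{-1}^1(1-t^2)^{\frac d2-1}\,dt\ge2\int_0^1(1-t)^{\frac d2-1}\,dt=\frac4d\,.
\]
Then $v=\Phi(y)$. With $e^{2b}=1+2\eta$, we have $\rho_\eta^{1/d}=\cosh y/\cosh(y+b)$, so that $R_\eta=\Phi(y+b)$ and
\begin{equation}\label{dR}
(1+2\eta)\,\partial_\eta R_\eta=\frac{d\Phi}{dy}(y+b)=I\,\rho_\eta\,\sin\psi\,.
\end{equation}
Write $d\Phi/dy=J(\Phi)$. Then $J(0)=J(1)=0$, $J'=-\,d\tanh y$ and
\[
J''=-\,d\,Z\cosh^{d-2}y\le-\,4\,.
\]
Hence $J(v)\ge2\,v\,(1-v)$. By \eqref{dR}, this means that
\[
\partial_\eta\log\frac{R_\eta}{1-R_\eta}\ge\frac2{1+2\eta}\,.
\]
Now let $\Omega$ have measure $v\in(0,1)$, and let $a$ and $\tilde a$ be its masses for the densities $\rho$ and $q\rho/\im{q\rho}$. Since $a\le R_\eta(v)$, we get
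\[
\frac{\tilde a}{1-\tilde a}\le\Lambda\,\frac a{1-a}\le\Lambda\,\frac{R_\eta(v)}{1-R_\eta(v)}\le\frac{R_{\tilde\eta}(v)}{1-R_{\tilde\eta}(v)}\,,
\]
that is, $\tilde a\le R_{\tilde\eta}(v)$.
\end{proof}

\subsection{A contraction argument}\label{Sec:Proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Pinching}]
Let $\rho=e^{du}$, $\tilde\rho=q\rho/\im{q\rho}$ and $\varepsilon=\lambda/\gamma^2<1$. The set of the $\eta\ge0$ such that $\rho\prec\rho_\eta$ is closed, and it is not empty by Lemma~\ref{Lem:Weight}. Let $\eta$ be its smallest element. The same lemma gives $\tilde\rho\prec\rho_{\tilde\eta}$ with $1+2\tilde\eta=\Lambda\,(1+2\eta)$.

According to \eqref{MF}, $u-\lambda\,\mathsf G\tilde\rho$ is constant. At any $v$ such that $u^*(v)$ is a regular value, Lemma~\ref{Lem:Flux} and Proposition~\ref{Prop:Key} yield
\[
-\,\gamma^2\,I^2\,(u^*)'\le\lambda\int_{\Omega_v}(-\Delta\,\mathsf G\tilde\rho)\,d\mu\le-\,\lambda\,I^2\,U_{\tilde\eta}'\,.
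\]
At almost any other $v$, we have $(u^*)'=0\le-\,U_{\tilde\eta}'$. Since $\varepsilon<1$, we read from \eqref{Slope} that $-\,\varepsilon\,U_{\tilde\eta}'\le-\,U_{\varepsilon\tilde\eta}'$. Altogether,
\[
-\,(u^*)'\le-\,\varepsilon\,U_{\tilde\eta}'\le-\,U_{\varepsilon\tilde\eta}'\quad\mbox{a.e.}
\]
Therefore $\rho^*/\rho_{\varepsilon\tilde\eta}$ is nondecreasing, and $\rho\prec\rho_{\varepsilon\tilde\eta}$ by the single crossing criterion. The minimality of $\eta$ now implies that
\[
2\,\eta\le2\,\varepsilon\,\tilde\eta=\varepsilon\,\big(\Lambda\,(1+2\eta)-1\big)\,.
\]
As $\varepsilon\Lambda<1$, this amounts to $1+2\eta\le(1-\varepsilon)/(1-\varepsilon\Lambda)$. We conclude with \eqref{Sup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Obata}]
Write $\tilde g=e^{2u}g$. Up to a constant factor, we may assume that $\im{e^{du}}=1$. An integration of \eqref{Q} shows that $\im{Q_{\tilde g}\,e^{du}}=(d-1)!$. In particular, a constant $Q$-curvature is positive. Hence $u$ solves \eqref{MF} with $\lambda=1$ and $q=Q_{\tilde g}$. Since $\gamma>1$, both assertions follow from Theorem~\ref{Thm:Pinching}.
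\end{proof}

\section{Flows, inequalities and higher orders}\label{Sec:Flow}

\subsection{Convergence of the nonlinear diffusion}

The barriers of Section~\ref{Sec:Rigidity} can be made time dependent.

\begin{proof}[Proof of Theorem~\ref{Thm:Flow}]
By \eqref{K} and \eqref{DeltaG}, $\nabla\mathsf G$ is bounded on $\mathrm L^\infty(M)$ and gains one derivative in the Sobolev spaces $\mathrm W^{k,r}(M)$, $1<r<\infty$. Standard semilinear parabolic theory then provides a unique smooth positive solution, which exists as long as it stays bounded. Its mass is preserved.

We may assume that $\Lambda>1$. Let
\[
\eta(t):=\tfrac12\,(\Lambda-1)\,e^{-d\,(\gamma^2-\lambda)\,t}\,,\qquad\delta(t):=\delta\big(\rho(t),\rho_{\eta(t)}\big)\,.
\]
The function $\delta$ is continuous, and $\delta(0)=0$ by Lemma~\ref{Lem:Weight}. In view of \eqref{Sup}, it suffices to prove that $\delta\equiv0$.

Fix a time $t$ at which $\delta(t)>0$. Then $\mathcal D(v):=\int_0^v(\rho^*-\rho_\eta)$ achieves its maximum at some $v_0\in(0,1)$, and $\ell:=\rho^*(v_0)=\rho_\eta(v_0)$. Since $\rho_\eta$ is strictly decreasing, $\rho^*$ cannot be constant on an interval having $v_0$ as an endpoint. Hence $\Omega:=\{\rho>\ell\}$ has measure $v_0$, and
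\[
\delta(t)=\io\rho-R_\eta(v_0)\,.
\]

\medskip\noindent\emph{The diffusion term.} Since $v_0$ is a maximum point, the inequality $\mathcal D''\le0$ holds on a subset of positive measure of any interval $(v_0,v_0+h)$. On this subset, $(\rho^*)'\le\rho_\eta'<0$. By Lemma~\ref{Lem:Flux}, there is therefore a sequence $v_k\downarrow v_0$ such that $\mu(\Omega_{v_k})=v_k$ and
\[
\int_{\Omega_{v_k}}\Delta\rho\,d\mu\le\gamma^2\,I(v_k)^2\,\rho_\eta'(v_k)\,.
\]
The sets $\Omega_{v_k}$ contain $\Omega$, so we may pass to the limit and get
\[
\io{\Delta\rho}\le\gamma^2\,I(v_0)^2\,\rho_\eta'(v_0)\,.
\]

\medskip\noindent\emph{The drift term.} The Lipschitz vector field $(\rho-\ell)_+\nabla\mathsf G\rho$ has a divergence with zero average. Using Proposition~\ref{Prop:Key} and $d\,\rho_\eta\,U_\eta'=\rho_\eta'$, we find that
\begin{align*}
-\,d\io{\nabla\cdot(\rho\,\nabla\mathsf G\rho)}&=d\,\ell\io{(-\Delta\,\mathsf G\rho)}\\
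&\le-\,I(v_0)^2\,\rho_\eta'(v_0)+d\,(d-1)\,\ell\,\delta(t)\,.
\end{align*}

\medskip\noindent\emph{Conclusion.} From \eqref{Slope}, $z\le2$ and \eqref{dR}, we obtain
\[
I^2\rho_\eta'=-\,d\,\eta\,\frac{I\,\rho_\eta\,\sin\psi}{1+\eta\,z}\le-\,d\,\eta\,\partial_\eta R_\eta\,.
\]
By the choice of $\eta(t)$, this means that $(\gamma^2-\lambda)\,I^2\rho_\eta'\le\partial_tR_{\eta(t)}$. Next, $\delta(t-h)\ge\io{\rho(t-h)}-R_{\eta(t-h)}(v_0)$ for the same set $\Omega$. Hence
\[
\limsup_{h\downarrow0}\frac{\delta(t)-\delta(t-h)}h\le\io{\partial_t\rho}-\partial_tR_{\eta(t)}(v_0)\le\lambda\,d\,(d-1)\,\Lambda^{d/2}\,\delta(t)\,,
\]
where we used $\ell\le\Lambda^{d/2}$. This holds whenever $\delta(t)>0$, and Gronwall's lemma shows that $\delta\equiv0$.
\end{proof}

\subsection{Legendre duality}

The functional dual to $\mathsf H_\lambda$ is the Onofri-Beckner functional
\[
\mathsf F_\lambda[u]:=\frac d{2\,\lambda\,(d-1)!}\im{u\,\mathsf Pu}+d\im u-\log\left(\im{e^{du}}\right).
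\]

\begin{corollary}\label{Cor:Ineq}
Assume that $0<\lambda<\gamma^2$. Let $u$ be smooth and let $\rho(t)$ be the solution of \eqref{Flow} with $\rho^{\rm in}=e^{du}/\im{e^{du}}$. Then
\begin{align*}
\mathsf H_\lambda[\rho^{\rm in}]&=\int_0^\infty\!\!\im{\rho\,\big|\nabla(\log\rho-\lambda\,d\,\mathsf G\rho)\big|^2}\,dt\,,\\
\mathsf F_\lambda[u]&=\mathsf H_\lambda[\rho^{\rm in}]+\frac d{2\,\lambda\,(d-1)!}\,\big\|\mathsf P^{1/2}(u-\lambda\,\mathsf G\rho^{\rm in})\big\|_2^2\,.
\end{align*}
In particular, $\mathsf F_\lambda[u]\ge\mathsf H_\lambda[\rho^{\rm in}]\ge0$, and these inequalities also hold for $\lambda=\gamma^2$.
\end{corollary}

\begin{proof}
The inner integral in the first identity is $-\frac d{dt}\mathsf H_\lambda[\rho(t)]$, and $\mathsf H_\lambda[\rho(t)]\to0$ by Theorem~\ref{Thm:Flow}. For the second identity, we expand the square and use
\[
\log\left(\im{e^{du}}\right)=d\im{\rho^{\rm in}\,u}-\im{\rho^{\rm in}\,\log\rho^{\rm in}}\,.
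\]
The case $\lambda=\gamma^2$ follows by continuity in $\lambda$.
\end{proof}

The completion of the square is taken from \cite{DJ}. The two inequalities could also be deduced from \cite{Bec} by rearrangement, which would not give the classification of critical points.

\subsection{Orders larger than the dimension}\label{Sec:Above}

From now on $\tau=s-\frac d2\in(0,1)$ and $p=(d+\tau)/\tau$. The first factor in \eqref{Fact} is no longer nonnegative. However, the first positive eigenvalue of $-\Delta$ is at least $d>c$, by Lichnerowicz's theorem.

\begin{proof}[Proof of Theorem~\ref{Thm:Above}]
Let $f=w^{-p}$ and $m=\im f$. By \eqref{Fact}, Equation \eqref{Neg} reads
\[
(\Delta+c)\,w=c\,\mathsf Kf\,.
\]
Hence $\im w=m$ and, with convergence in $\mathrm L^2$,
\begin{equation}\label{Rep}
\Delta w=c\,(\mathsf Kf-m)+c^2\int_0^\infty e^{ct}\,\big(e^{t\Delta}\,\mathsf Kf-m\big)\,dt\,.
\end{equation}
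On the sphere, define
\[
F_\eta:=a_\eta\,(1+\eta\,z)^{-(d+\tau)}\,,\qquad w_\eta:=F_\eta^{-1/p}=a_\eta^{-1/p}\,(1+\eta\,z)^\tau\,,
\]
where $a_\eta$ is such that $\int_0^1F_\eta=m$. Since $F_\eta/\rho_\eta$ is nonincreasing, we have $\int_0^vF_\eta\ge m\,R_\eta(v)$. By Lemma~\ref{Lem:Weight}, there is therefore a smallest $\eta\ge0$ such that $f\prec F_\eta$. Assume by contradiction that $\eta>0$.

By \eqref{Cov}, the solution $W$ of $(\Delta+c)\,W=c\,\mathsf KF_\eta$ on $\Sp$ is $W=\kappa\,w_\eta$ for some $\kappa>0$. The function $t\mapsto t^{-1/p}$ is convex and $F_\eta$ is nonincreasing, so the Hardy-Littlewood-P\'olya inequality gives
\[
\kappa\int_0^1w_\eta=m=\im{f^{-1/p}}\le\int_0^1F_\eta^{-1/p}=\int_0^1w_\eta\,.
\]
Hence $\kappa\le1$.

The function $W$ satisfies \eqref{Rep} with $f$ replaced by $F_\eta$. By \eqref{K} and Lemma~\ref{Lem:Heat}, for any set $\Omega$ of measure $v$, we get
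\[
\io{\Delta w}\le\int_0^v\Delta W=\kappa\,I^2\,w_\eta'\le I^2\,w_\eta'\,.
\]
Let $w_*=-(-w)^*$ be the nondecreasing rearrangement of $w$. Applying Lemma~\ref{Lem:Flux} to $-w$, and using $w_\eta'\ge0$ at the points where $w_*'=0$, we obtain
\[
w_*'\le\gamma^{-2}\,w_\eta'\quad\mbox{a.e.}
\]
As $\xi\to\eta$, the ratio
\[
\frac{w_\xi'}{w_\eta'}=\frac\xi\eta\left(\frac{a_\eta}{a_\xi}\right)^{1/p}\left(\frac{1+\xi\,z}{1+\eta\,z}\right)^{\tau-1}
\]
converges uniformly to $1$. Since $\gamma>1$, we have $w_*'\le w_\xi'$ for some $\xi<\eta$, so that $w_*-w_\xi$ is nonincreasing. Then $f^*-F_\xi=w_*^{-p}-w_\xi^{-p}$ is first nonpositive and then nonnegative. Thus $f\prec F_\xi$, which contradicts the minimality of $\eta$.

We conclude that $\eta=0$. Hence $w$ is constant, and $w=1$ by \eqref{Neg}.

Finally, let $d$ be odd and $s=(d+1)/2$. The metric $w^{-4}g$ has constant $Q$-curvature of order $d+1$ if and only if $\mathsf P_sw=C\,w^{-p}$ for some constant $C$. An integration shows that $C$ has the sign of $\mathsf P_s(1)\neq0$. A constant multiple of $w$ therefore solves \eqref{Neg}.
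\end{proof}

\section{Concluding remarks}\label{Sec:Conclusion}

When $d=2$, the flow used in \cite{Dol} to relate Onofri's inequality and its dual is the super-fast diffusion equation. Its geometric counterpart in even dimension $d$ is the $Q$-curvature flow $\partial_t\tilde g=-(Q_{\tilde g}-\overline Q)\,\tilde g$, where $\overline Q$ is the average of $Q_{\tilde g}$. S.~Brendle \cite{Bre} proved that this flow is global and converges to a metric with constant $Q$-curvature under two conditions: the operator of order $d$ is nonnegative with kernel reduced to the constants, and the total $Q$-curvature is less than $(d-1)!\,|\Sp|$. Both conditions hold in the setting of Theorem~\ref{Thm:Obata}, the second one by Bishop's theorem. The limit is now identified: for any initial metric in the conformal class, the flow converges to a multiple of the Einstein metric.

Our results do not cover the orders smaller than $d$. For $s<d/2$, the equation is $\mathsf P_sw=\mathsf P_s(1)\,w^p$ with $p>1$. The function $t\mapsto t^{1/p}$ is concave, and the inequality $\kappa\le1$ of Section~\ref{Sec:Above} is reversed. This reflects the fact that sums of several bubbles are then approximate solutions, which an isoperimetric inequality cannot rule out. To our knowledge, Obata's statement is still open for the GJMS operators of order $2k$ with $6\le2k<d$. In dimension six there is no such order, and \cite{Oba}, \cite{Vet} and Theorem~\ref{Thm:Obata} together cover all orders up to the critical one.

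\end{document}
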